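\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\newcommand{\R}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\title[A blow-up criterion involving only the free surface]{A blow-up criterion for the gravity-capillary waves system involving only the free surface}
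\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article concerns the breakdown of gravity-capillary waves, in any dimension and over an arbitrary bottom. We prove that H\"older norms of the free surface control those of the fluid velocity, with a loss arbitrarily close to $3/2$ derivatives. As a consequence, every condition on the velocity can be deleted from the blow-up criterion of de Poyferr\'e and Nguyen.

For smooth data we also lower by one derivative the regularity required uniformly in time: a solution that stays away from the bottom continues as long as the surface elevation lies in $L^\infty_tC^{1+\eps}\cap L^1_tC^{5/2+\eps}$. Both exponents are within $\eps$ of scaling.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gravity-capillary waves are described by two unknowns, the elevation $\eta$ of the free surface and the trace $\psi$ of the velocity potential. From a paradifferential reduction of the equations, de Poyferr\'e and Nguyen \cite{PN} deduced that a solution which stays away from the bottom can be continued as long as
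\begin{equation}\label{old}
\eta\in L^\infty_tC^{2+\eps}\cap L^1_tC^{\frac52+\eps},\qquad
\nabla\psi\in L^\infty_tB^0_{\infty,1}\cap L^1_tC^1_* .
\end{equation}
Two features of \eqref{old} call for improvement. First, it leaves open the possibility that the velocity blows up under a surface that remains regular, whereas Craig and Wayne \cite{CW} asked for a description of breakdown in geometric terms, such as the divergence of the curvature. Second, when gravity is neglected the equations are invariant under
\begin{equation}\label{scaling}
(\eta,\psi)\longmapsto\big(\Lambda\eta,\ \Lambda^{\frac12}\psi\big)\big(\Lambda^{-\frac32}t,\ \Lambda^{-1}x\big),
\end{equation}
and the norm $L^\infty_tC^{2+\eps}$ lies a full derivative above this scaling.

We show that the conditions on $\psi$ in \eqref{old} {\it follow from those on $\eta$}, and that for smooth data $C^{2+\eps}$ {\it can be replaced by $C^{1+\eps}$}. We first fix the setting, which is that of \cite{ABZ1,PN}.

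\subsection{The Zakharov/Craig-Sulem formulation}
Let $d\ge1$ and write $X=(x,y)\in\R^d\times\R$. The fluid occupies $\Omega_t=\mathcal O\cap\{y<\eta(t,x)\}$, where $\mathcal O$ is a fixed connected open set containing a strip around the free surface $\Sigma_t=\{y=\eta(t,x)\}$. The bottom $\Gamma=\partial\Omega_t\setminus\Sigma_t$ is fixed. It may be empty, and no regularity is required of it. We put
\[
\varrho=\eta(t,x)-y,\qquad \cS_a=\{0<\varrho<a\},\qquad N=(-\nabla\eta,1),
\]
and call $\varrho$ the depth and $-\varrho$ the height of a point. If $\dist(\Sigma_t,\Gamma)\ge h$, then $\cS_h\subset\Omega_t$.

Let $\phi$ be the variational solution of $\Delta\phi=0$, $\phi|_{\Sigma}=\psi$, $\partial_n\phi|_\Gamma=0$ (see \cite{ABZ1}). The velocity is $v=\nabla_{x,y}\phi$, and $(V,B)$ denotes its trace on $\Sigma$. Thus $\nabla\psi=V+B\nabla\eta$, and the Dirichlet-Neumann operator is $G(\eta)\psi=B-V\cdot\nabla\eta$. With $g>0$, the system reads
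\begin{equation}\label{ww}
\left\{\begin{aligned}
\partial_t\eta&=G(\eta)\psi,\\
\partial_t\psi&=-g\eta-H(\eta)-\tfrac12\big(|V|^2+B^2\big)+B\,G(\eta)\psi,
\end{aligned}\right.
\qquad H(\eta)=-\dive\frac{\nabla\eta}{|N|}.
\end{equation}
It conserves the energy
\[
\mathcal H=\frac12\int_{\Omega_t}|v|^2\,dX+\frac g2\int\eta^2\,dx+\int(|N|-1)\,dx .
\]

Let $\sigma>2+\frac d2$. By Alazard-Burq-Zuily \cite{ABZ1}, data in $H^{\sigma+\frac12}\times H^\sigma$ with $\dist(\Sigma_0,\Gamma)>0$ generate a unique maximal solution in $C([0,T^*);H^{\sigma+\frac12}\times H^\sigma)$ that does not touch the bottom. Set $h(T^*)=\inf_{t<T^*}\dist(\Sigma_t,\Gamma)$. The criterion \cite[Theorem 1.3]{PN} states that if $T^*<\infty$, then for every $\eps>0$
\begin{equation}\label{PN}
\sup_{t<T^*}\big(\|\eta\|_{C_*^{2+\eps}}+\|\nabla\psi\|_{B^0_{\infty,1}}\big)
+\int_0^{T^*}\big(\|\eta\|_{C_*^{\frac52+\eps}}+\|\nabla\psi\|_{C^1_*}\big)dt+\frac1{h(T^*)}=+\infty .
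\end{equation}
In particular, for data in $H^\infty$ the time $T^*$ does not depend on $\sigma$. Here $C^\alpha_*$ is the Zygmund space, which is the H\"older space $C^\alpha$ when $\alpha>0$ is not an integer.

\subsection{Main results}
Our main theorem is the following.

\begin{theo}\label{main}
Let $d\ge1$, $\sigma>2+\frac d2$ and $0<\eps<\frac12$. Let $(\eta,\psi)$ be a maximal solution of \eqref{ww} in $H^{\sigma+\frac12}\times H^\sigma$ with $T^*<\infty$.
\begin{enumerate}
\item[1.] We have
\begin{equation}\label{crit1}
\sup_{t<T^*}\|\eta(t)\|_{C^{2+\eps}}+\int_0^{T^*}\|\eta(t)\|_{C^{\frac52+\eps}}\,dt+\frac1{h(T^*)}=+\infty .
\end{equation}
\item[2.] If $\sigma\ge4+\frac{d+1}\eps$, and in particular if the data belong to $H^\infty$, then
\begin{equation}\label{crit2}
\sup_{t<T^*}\|\eta(t)\|_{C^{1+\eps}}+\int_0^{T^*}\|\eta(t)\|_{C^{\frac52+\eps}}\,dt+\frac1{h(T^*)}=+\infty .
\end{equation}
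\end{enumerate}
\end{theo}

\begin{rema}
1. The criterion \eqref{crit1} is \eqref{PN}, under the same hypotheses, with both velocity terms deleted.

2. For $\eps=0$, the homogeneous versions of both norms in \eqref{crit2} are invariant under \eqref{scaling}. Corner singularities with bounded slope that are self-similar under this scaling were recently constructed in \cite{CCGGP}, for $d=1$ and outside our Sobolev class. We do not treat the endpoint $\eps=0$, and we do not prove \eqref{crit2} for $\sigma$ close to $2+\frac d2$.
\end{rema}

With regard to the question of Craig and Wayne, we obtain a statement in terms of the slope and the mean curvature.

\begin{coro}\label{curv}
Consider a maximal solution with data in $H^\infty$ and $T^*<\infty$. Then the surface approaches the bottom, or $\sup_{t<T^*}\|\nabla\eta\|_{L^\infty}=\infty$, or else, for all $q\in(d,\infty]$ and $\eps\in(0,\frac12)$,
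\[
\sup_{t<T^*}\|H(\eta)\|_{L^q}+\int_0^{T^*}\|H(\eta)\|_{C^{\frac12+\eps}}\,dt=+\infty .
\]
\end{coro}

The main new ingredient is an a priori estimate of the velocity by the surface. It requires no smallness, and it involves the initial velocity only through the energy.

\begin{theo}\label{vel}
Let $\sigma>2+\frac d2$, $0<\eps<\frac12$, $h>0$ and $A^{-1}\le T\le A$. Let $(\eta,\psi)\in C([0,T];H^{\sigma+\frac12}\times H^\sigma)$ solve \eqref{ww}, with
\[
\mathcal H\le A,\qquad\|\eta(t)\|_{C^{1+\eps}}\le A,\qquad\dist(\Sigma_t,\Gamma)\ge h\qquad(0\le t\le T).
\]
\begin{enumerate}
\item[1.] There is $C=C(d,g,h,\eps,A)$ such that $|v|\le C\varrho^{\eps-\frac12}$ in $\cS_{h/2}$ for all $t\in[0,T]$.
\item[2.] Let $p\in[1,\infty]$, $\alpha\in(\frac32,3)\setminus\{2\}$ and $0<r<\min\{\alpha-\frac32,\sigma-1-\frac d2\}$, $r\neq1$. Then, with $C$ depending also on $\alpha$ and $r$,
\[
\|v\|_{L^p([0,T];C^r(\cS_{h/2}))}\le C\big(1+\|\eta\|_{L^p([0,T];C^\alpha)}\big).
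\]
\end{enumerate}
\end{theo}

Several other blow-up criteria are available. Without surface tension we mention Wang-Zhang \cite{WZ}, de Poyferr\'e \cite{dP} and Ifrim-Pineau-Tataru-Taylor \cite{IPTT}. The last of these also controls the surface uniformly in $C^{1+\eps}$, together with a Lipschitz norm of the velocity. With surface tension, Julin-La Manna \cite{JL}, Luo-Zhou \cite{LZ}, Hao-Luo-Yang \cite{HLY} and Luo-Yang \cite{LY} treat rotational flows in other geometries. Each of their criteria contains a norm of the velocity. For instance, the irrotational case of \cite{HLY} requires the normal velocity to be bounded in $H^{5/2}$. To our knowledge, Theorem \ref{main} is the first criterion with no such norm.

For $d=1$ and infinite depth, Wan \cite{Wan} obtained from cubic energy estimates a criterion in holomorphic coordinates, which corresponds to
\[
\eta\in L^\infty_tC^{1+}\cap L^2_tC^{2+},\qquad v\in L^\infty_tC^{0+}\cap L^2_tC^{\frac12+}.
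\]
His condition on $\eta$ is a quarter of a derivative above scaling, and it neither implies nor follows from ours. Theorem \ref{vel} shows that his two conditions on $v$ are also consequences of bounds on the surface, namely $\eta\in L^\infty_tC^{\frac32+}\cap L^2_tC^{2+}$.

Let us describe the proofs. For the linearized equation $\partial_t^2\eta+|D|^3\eta=0$, Theorem \ref{vel} comes from Landau's inequality, which bounds a first time derivative by the function and its second derivative. In the nonlinear problem the second derivative contains a term quadratic in $v$, for which no adequate bound is known beforehand. We apply Landau's inequality to high derivatives of the Newtonian potential of the fluid region, evaluated just above the surface. The quadratic term is then a volume integral, and it can be absorbed by adapting the time step to the unknown size of $v$. Testing a free boundary problem against harmonic functions is a classical device; see Richardson \cite{Ri} for Hele-Shaw flows, and \cite{AFM} and the virial identities of \cite{AZ} for water waves.

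For \eqref{crit2} we rescale, at each time, so that the H\"older norms become of size one. We then need an energy estimate whose constants involve no $L^2$-based norm, which is not the case in \cite{PN}. Its proof uses the good unknown and the parabolic factorization of Alazard-M\'etivier \cite{AM} and \cite{ABZ1,PN}, and an energy modelled on that of Shatah-Zeng \cite{SZ}.

Theorem \ref{vel} is proved in Section \ref{sec:vel}. Section \ref{sec:para} contains the paralinearization at unit scale. The energy estimate and the blow-up criteria are established in Section \ref{sec:apriori}. The facts we quote about paradifferential operators are stated in the Appendix.

\section{Elliptic estimates and control of the velocity}\label{sec:vel}

We work under the hypotheses of Theorem \ref{vel}. We may assume $h\le1$, because at depth between $\frac12$ and $\frac h2$ the energy bounds all derivatives of $v$. Set
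\[
\gamma=\tfrac12-\eps,\qquad k=11,\qquad h_0=\frac h{8(1+A)},\qquad\cB_\alpha(t)=1+\|\eta(t)\|_{C^\alpha}.
\]
Constants $C$ do not depend on the small parameters $\delta,\theta,\ell_0$ introduced below, unless this is indicated. The boundary Schauder estimates \cite[Chapters 6 and 8]{GT} give $\sup_{t\le T}\|v\|_{C^r(\cS_{h/2})}<\infty$ for noninteger $0<r<\sigma-1-\frac d2$. We use this only qualitatively, in order to absorb terms.

\subsection{Identities}
Write $\zeta=\nabla\eta$ and, for $-h<z\le0$,
\[
f(x,z)=\phi(x,\eta(x)+z),\qquad(w,b)(x,z)=v(x,\eta(x)+z),\qquad J=b-\zeta\cdot w .
\]
The chain rule and $\Delta\phi=0$ give
\begin{equation}\label{flat}
\partial_zf=b,\qquad\nabla f=w+\zeta b,\qquad\partial_zJ+\dive w=0 .
\end{equation}
Hence, for $0<a<h$,
\begin{equation}\label{flux}
G(\eta)\psi=J(\cdot,-a)-\dive\int_{-a}^0w\,dz,\qquad
\nabla\psi=(w+\zeta b)(\cdot,-a)+\nabla\int_{-a}^0b\,dz .
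\end{equation}

Let $\Phi$ be the fundamental solution of $-\Delta$ in $\R^{d+1}$. Fix $\chi\in C_0^\infty(B(0,2h_0))$ equal to $1$ on $B(0,h_0)$, and put $K_\beta=\partial^\beta(\chi\Phi)$. Then $|K_\beta(X)|\le C|X|^{1-d-|\beta|}$ for $|\beta|\ge1$.

Given $0<\ell\le h_0/4$, we call a point $Z$ {\it admissible} if its height belongs to $[\ell/4,4\ell]$. In that case $\Omega\cap B(Z,2h_0)$ is the part of the ball lying below $\Sigma$, it is contained in $\cS_{h/2}$, and its distance to $Z$ is at least $c\ell$. For $|\beta|=k$ and $K=K_\beta(\cdot-Z)$, define
\[
m(t)=\ell^{k-1}\int_{\Omega_t}K\,dX,\qquad q(t)=\ell^{k-1}\int_{\Omega_t}\nabla K\cdot v\,dX .
\]

\begin{lemm}\label{moments}
As long as the fixed point $Z$ is admissible, $m'=q$, and there is a function $\tilde q=q+O(\ell^{k-1})$ such that
\[
\tilde q\,'=\ell^{k-1}\Big(\int_{\Omega_t}\nabla^2K(v,v)\,dX+\int_{\R^d}\frac{\nabla^2K(N,N)}{|N|}\Big|_{y=\eta}dx-g\int_{\Omega_t}\partial_yK\,dX+O(1)\Big).
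\]
\end{lemm}

\begin{proof}
The first equation of \eqref{ww} and the divergence theorem give $m'=q$. Choose $i$ with $\beta_i\ge1$ and set
\[
\Theta=(\Theta',\Theta^y)=\nabla K-e_i\,\big(\partial^{\beta-e_i}\Delta(\chi\Phi)\big)(\cdot-Z).
\]
Away from $Z$, this field is divergence free, and $\Theta-\nabla K$ is supported in $B(Z,2h_0)$ with bounded derivatives. Put $\tilde q=\ell^{k-1}\int_{\Omega_t}\Theta\cdot v=\ell^{k-1}\int\psi\,\Theta\cdot N\,dx$, where $\Theta$ is evaluated on $\Sigma_t$ in the last integral. There $\partial_t(\Theta\cdot N)=-\dive(\Theta'\partial_t\eta)$. Using \eqref{ww} and $\nabla\psi=V+B\nabla\eta$, we get
\begin{align*}
\ell^{1-k}\tilde q\,'&=\int\big(\partial_t\psi\;\Theta\cdot N+\partial_t\eta\,\nabla\psi\cdot\Theta'\big)dx\\
&=\int\big((v\cdot\Theta)v-\tfrac12|v|^2\Theta\big)\cdot N\,dx-\int\big(H(\eta)+g\eta\big)\Theta\cdot N\,dx .
\end{align*}
Since $v$ is divergence free and curl free, the first integral on the last line equals $\int_\Omega\nabla\Theta(v,v)$. Next, $\int\eta\,\Theta\cdot N\,dx=\int_\Omega\Theta^y$. The first variation of area, with $n=N/|N|$, gives
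\[
\int H(\eta)\,\Theta\cdot N\,dx=\int_\Sigma\dive_\Sigma\Theta\,dS=-\int_\Sigma\nabla\Theta(n,n)\,dS .
\]
Finally, replacing $\Theta$ by $\nabla K$ costs $O(1)$ in each term, because $\|v\|_{L^2}\le C$.
\end{proof}

\subsection{Estimates at a fixed time}
The next lemma says that the geometric terms are small when the surface is regular.

\begin{lemm}\label{flatness}
Let $\alpha\in(1,3)\setminus\{2\}$, let $Z$ be admissible, and let $K=K_\beta(\cdot-Z)$ with $|\beta|=j$. Let $F\in C^\infty(\R^d)$, and let $P$ be a polynomial of degree at most $2$ with $|P(X)|\le(1+|X-Z|/\ell)^2$. Then
\begin{align}
\Big|\int_{\R^d}(KP)(x,\eta(x))\,F(\nabla\eta)\,dx\Big|&\le C\cB_\alpha\,\ell^{\alpha-j}&&\text{if }j\ge8,\label{fl1}\\
\Big|\int_\Omega KP\,dX\Big|&\le C\cB_\alpha\,\ell^{\alpha+1-j}&&\text{if }j\ge11.\label{fl2}
\end{align}
\end{lemm}

\begin{proof}
Replacing $\chi\Phi$ by $\Phi$ changes the integral in \eqref{fl1} by $O(\ell^{-2})$, which is acceptable. Take as origin the point of $\Sigma$ below $Z$, and dilate by $1/\ell$. This factors out $\ell^{1-j}$, so we must show that the rescaled integral is $O(\omega)$, where $\omega=\ell^{\alpha-1}\cB_\alpha$.

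Write the rescaled surface as $y=\zeta_0\cdot x+e(x)$, with $e(0)=0$ and $\nabla e(0)=0$. Let $e_2$ be the quadratic Taylor term of $e$ if $\alpha>2$, and $e_2=0$ otherwise. Taylor's formula and the interpolation inequality $\|\nabla\eta\|^2_{C^{(\alpha-1)/2}}\le C\|\nabla\eta\|_{L^\infty}\|\eta\|_{C^\alpha}$ give
\[
|e-e_2|+|\nabla(e-e_2)|+|e|^2+|\nabla e|^2\le C\omega\langle x\rangle^4 .
\]
Expand the integrand to first order in $(e,\nabla e)$, then replace $e$ by $e_2$. The intermediate graphs $y=\zeta_0\cdot x+\vartheta e(x)$, $0\le\vartheta\le1$, pass through the origin and have slope at most $A$. On them, $|X-Z|$ is therefore comparable to $\langle x\rangle$. The total error is at most $C\omega\int\langle x\rangle^{7-d-j}dx\le C\omega$.

What remains is a sum of integrals, over the hyperplane $y=\zeta_0\cdot x$, of a derivative of $\Phi(\cdot-Z)$ of order at least $j$ against a polynomial of degree at most $4$. By harmonicity, such a derivative is a combination of terms containing at least $j-1\ge5$ tangential derivatives. Integration by parts shows that these integrals vanish. This proves \eqref{fl1}.

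For \eqref{fl2}, use $\int_\Omega(\partial_iK')P=\int K'PN_i\,dx-\int_\Omega K'\partial_iP$ three times and apply \eqref{fl1}, noting that $\ell\,\partial_iP$ obeys the same bound as $P$ up to a constant.
\end{proof}

We now recover the velocity from the quantities $q$, by the method of images.

\begin{lemm}\label{images}
There is $C_0=C_0(d)$ such that for every $\delta>0$ the following holds if $\ell_0$ is small enough, depending on $(\delta,d,h,\eps,A)$. Let $Y$ have depth $\ell\le\ell_0$, let $X_0\in\Sigma$ be the point above $Y$, and let $Z$ be the mirror image of $Y$ in the tangent plane at $X_0$. Then the height of $Z$ lies in $[\ell/2,3\ell/2]$. Moreover, if $u$ is harmonic in $\Omega\cap B(X_0,3h_0)$ and satisfies there
\[
|\nabla u(X)|\le L\big(1+(\ell/\varrho(X))^{\frac12}\big)\big(1+|X-X_0|/\ell\big)^2,
\]
then
\[
\ell^{k-1}|\nabla^ku(Y)|\le C_0\,\ell^{k-1}\max_{|\beta|=k}\Big|\int_\Omega\nabla K_\beta(X-Z)\cdot\nabla u\,dX\Big|+\delta L .
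\]
\end{lemm}

\begin{proof}
The height of $Z$ is $\ell+O(\ell^{1+\eps})$, which gives the first claim.

Consider next a half-space $\mathbf H=\{y<\zeta_0\cdot x\}$, with outer normal $\nu$ and associated reflection $\mathcal R$. Let $Z\notin\overline{\mathbf H}$, and let $u$ be harmonic in $\mathbf H$ with $|\nabla u|\le(1+\varrho^{-1/2})(1+|X|)^2$. Put $\varphi=\partial^\beta\Phi(\cdot-Z)$. The function $\varphi\circ\mathcal R-\varphi$ vanishes on $\partial\mathbf H$ and has normal derivative $-2\partial_\nu\varphi$ there. Green's formulas thus give
\begin{equation}\label{half}
(-1)^k\partial^\beta(u\circ\mathcal R)(Z)=2\int_{\mathbf H}\nabla\varphi\cdot\nabla u\,dX .
\end{equation}
To justify this, apply them to $u(\cdot-a\nu)$, which is smooth up to the boundary, and let $a\to0$. There is no contribution from infinity since $k=11$. By \eqref{half}, $|\nabla^ku(\mathcal RZ)|\le C_0\max_\beta|\int_{\mathbf H}\nabla\varphi\cdot\nabla u|$ for some $C_0=C_0(d)$.

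Suppose that the lemma fails with this $C_0$, for some $\delta>0$, along a sequence with $\ell_n\to0$ and $L=1$. Rescale the functions to $\ell_n^{-1}\big(u_n(X_{0,n}+\ell_nX)-u_n(Y_n)\big)$. By the $C^{1+\eps}$ bound, a subsequence of the rescaled surfaces converges in $C^1_{\rm loc}$ to a hyperplane $\partial\mathbf H$. A further subsequence of the rescaled functions converges in $C^\infty_{\rm loc}(\mathbf H)$ to a function $u$ as above. In the coordinates $(x,z)=(x,-\varrho)$, the rescaled integrands are dominated by the integrable function $C(1+|z|^{-1/2})\langle(x,z)\rangle^{2-d-k}$. Passing to the limit, we contradict the inequality deduced from \eqref{half}.
\end{proof}

\begin{lemm}\label{integr}
Let $r\in(-1,2)\setminus\{0,1\}$, and suppose that $|\nabla^k\phi|\le L\varrho^{r+1-k}$ in $\cS_{\ell_0}$. Then $CL+C(\ell_0)$ bounds $\sup_{\cS_{h/2}}\varrho^{-r}|v|$ if $r<0$, and it bounds $\|v\|_{C^r(\cS_{h/2})}$ if $r>0$.
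\end{lemm}

\begin{proof}
By the energy bound and interior estimates, $v$ and its derivatives of order at most $k$ are bounded by $C(\ell_0)$ for $\ell_0\le\varrho\le h/2$. Integrate in $y$, starting from the depth $h/2$. If $r<0$, this gives the claim. If $r>0$, it gives $|\nabla^{[r]+1}v|\le CL\varrho^{r-[r]-1}+C(\ell_0)$. The H\"older bound follows by joining two points at a small distance $a$ through a path of length $O(a)$ that first descends vertically to depth at least $a$.
\end{proof}

\subsection{Proof of Theorem \ref{vel}}
Let $Q_\ell(t)$ be the supremum of $|q(t)|$ over $|\beta|=k$ and over the points $Z$ whose height at time $t$ lies in $[\ell/2,3\ell]$. Let $R_\ell(t)$ be the supremum of $\ell^{k-1}|\int_{\Omega_t}\nabla^2K(v,v)|$ over $|\beta|=k$ and admissible $Z$. Set
\[
M=1+\sup_{t\le T}\ \sup_{\cS_{h/2}}\varrho^\gamma|v|<\infty .
\]

{\bf Step 1.} {\it Interpolation in time.} Let $\eta_a$ be a mollification of $\eta$ at scale $a=\ell/(16(1+A))$. Then $|\eta-\eta_a|\le\ell/16$, and the first identity in \eqref{flux} gives $|\partial_t\eta_a|\le CM\ell^{-\gamma}$. Hence there is $c_0>0$ such that $\eta$ varies by at most $\ell/4$ on any time interval of length
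\begin{equation}\label{tau}
\tau\le\min\{c_0\ell^{1+\gamma}/M,\ T/2\}.
\end{equation}
Let $t'=t+\tau$ if $t\le T/2$ and $t'=t-\tau$ otherwise, and let $I$ be the interval between $t$ and $t'$. The points $Z$ entering $Q_\ell(t)$ stay admissible on $I$. Since $m'=q$,
\[
|q(t)|\le\tau^{-1}\big(|m(t)|+|m(t')|\big)+C\ell^{k-1}+\int_I|\tilde q\,'| .
\]
By Lemma \ref{flatness}, $|m|\le C\cB_\alpha\ell^\alpha$, while the contributions of surface tension and gravity to $\tilde q\,'$ are $O(\cB_\alpha\ell^{\alpha-3})$. Therefore, for $\alpha\in(1,3)\setminus\{2\}$,
\begin{equation}\label{landau}
Q_\ell(t)\le C\frac{\ell^\alpha}\tau\big(\cB_\alpha(t)+\cB_\alpha(t')\big)+C\ell^{k-1}+C\int_I\big(\ell^{\alpha-3}\cB_\alpha+R_\ell\big).
\end{equation}

{\bf Step 2.} {\it Proof of part 1.} Since $2\gamma<1$,
\[
R_\ell\le CM^2\ell^{k-1}\int_{\Omega\cap B(Z,2h_0)}|X-Z|^{-1-d-k}\varrho^{-2\gamma}\,dX\le CM^2\ell^{-1-2\gamma}.
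\]
Let $0<\theta\le c_0$ and $\ell\le\ell_0$, with $\ell_0$ small. We apply \eqref{landau} with $\alpha=1+\eps$ and $\tau=\min\{\theta\ell^{1+\gamma}/M,\ \ell^{3/2}\}$. As $\gamma+\eps=\frac12$, this yields
\[
\ell^\gamma Q_\ell(t)\le C+C\big(\theta+\ell^\eps/\theta\big)M .
\]
Lemma \ref{images}, with $u=\phi$ and $L=M\ell^{-\gamma}$, now gives in $\cS_{\ell_0}$
\[
\varrho^{k-1+\gamma}|\nabla^k\phi|\le C+C\big(\theta+\ell_0^\eps/\theta+\delta\big)M .
\]
By Lemma \ref{integr} with $r=-\gamma$, we get $M\le C(\ell_0)+C(\theta+\ell_0^\eps/\theta+\delta)M$. Choosing $\theta$ and $\delta$ small, and then $\ell_0$ small, we conclude that $M\le C$.

{\bf Step 3.} {\it Proof of part 2.} Put $W(t)=\|v(t)\|_{C^r(\cS_{h/2})}$. Let $Z$ be admissible, and let $Y$ be a point of depth comparable to $\ell$ with $|Y-Z|\le C\ell$. Let $P$ be the Taylor polynomial of $v$ at $Y$ of degree $[r]\in\{0,1\}$. It is the gradient of a harmonic polynomial of degree at most $2$. By Step 2 and interior estimates, we have in $\Omega\cap B(Z,\frac72h_0)$
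\begin{equation}\label{taylor}
|P|\le C\ell^{-\gamma}(1+|X-Z|/\ell),\qquad|v-P|\le CW|X-Z|^r ,
\end{equation}
and the first bound holds for all $X$. Write $v\otimes v=P\otimes P+(v-P)\otimes v+P\otimes(v-P)$. We estimate the first term by \eqref{fl2}, and the other two by \eqref{taylor} and Step 2:
\[
R_\ell\le C\cB_\alpha\ell^{\alpha-2-2\gamma}+CW\ell^{r-1-\gamma}\le C\cB_\alpha\ell^{\alpha-3}+CW\ell^{r+\eps-\frac32}.
\]
Since $M\le C$ and $1+\gamma<\frac32$, the choice $\tau=\ell^{3/2}$ satisfies \eqref{tau} for $\ell\le\ell_0$ small. Taking the $L^p$ norm in time of \eqref{landau}, we obtain
\begin{equation}\label{Qp}
\|Q_\ell\|_{L^p}\le C\ell^{\alpha-\frac32}\|\cB_\alpha\|_{L^p}+C\ell^{r+\eps}\|W\|_{L^p}.
\end{equation}

Now let $Y\in\cS_{\ell_0}$, and let $\ell$ be the dyadic number with $\ell\le\varrho(Y)<2\ell$. Apply Lemma \ref{images} at $Y$ to a function $u$ with $\nabla u=v-P$, taking $L=CW\ell^r$. We have $\nabla^ku=\nabla^k\phi$, and \eqref{fl2} gives $\ell^{k-1}|\int_\Omega\nabla K\cdot P|\le C\cB_\alpha\ell^{\alpha-1-\gamma}\le C\cB_\alpha\ell^r$. Thus
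\[
\varrho^{k-1-r}|\nabla^k\phi(Y)|\le C\ell^{-r}Q_\ell+C\cB_\alpha+C\delta W .
\]
By Lemma \ref{integr}, at each time,
\[
W\le C(\ell_0)\cB_\alpha+C\delta W+C\sum_{\ell\le\ell_0\text{ dyadic}}\ell^{-r}Q_\ell .
\]
Since $r<\alpha-\frac32$, we can sum \eqref{Qp} to get $\|W\|_{L^p}\le C(\ell_0)\|\cB_\alpha\|_{L^p}+C(\delta+\ell_0^\eps)\|W\|_{L^p}$. The last term is absorbed by choosing $\delta$, then $\ell_0$, small. \qed

\section{Paralinearization of the system at unit scale}\label{sec:para}

Fix an integer $n\ge3$, and put $s=\frac{3n+1}2$. We consider a solution of \eqref{ww} in $H^{\sigma+\frac12}\times H^\sigma$, with $\sigma\ge s+2$ and $\sigma>2+\frac d2$, at a time when
\begin{equation}\label{unit}
\dist(\Sigma,\Gamma)\ge4,\qquad g+g\|\eta\|_{L^\infty}+\|\nabla\eta\|_{C^{\frac32+\delta}}+\|v\|_{C^{1+\delta}(\cS_2)}\le A_1 .
\end{equation}
From now on, $\delta\in(0,\frac14)$ is a fixed H\"older exponent. In this section and in Proposition \ref{energy}, {\it all constants depend only on $(d,s,\delta,A_1)$}. Set
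\[
D=\|\eta\|_{\dot H^{s+\frac12}}+\|\psi\|_{\dot H^s},\qquad L=\|\nabla\eta\|_{L^2}+\|v\|_{L^2(\Omega)},\qquad\cN=D+L,
\]
and write $O(\mathcal X)$ for a function whose norm in the space $\mathcal X$ is $\les\cN$. Averaging the second identity in \eqref{flux} over $a\in(0,1)$ gives $\|\nabla\psi\|_{H^{-1}}\les L$. With $U=\psi-T_B\eta$ and the high-frequency projector $\Pi$ of the Appendix, it follows that
\[
\Pi\eta=O(H^{s+\frac12}),\quad\zeta=O(H^{s-\frac12}),\quad\nabla\psi=O(H^{s-1}),\quad\Pi U=O(H^s).
\]

\subsection{Symbols}
As in \cite{ABZ1,PN}, let $\mathfrak S^m$ be the class of symbols
\[
a=a^{(m)}+a^{(m-1)}=F(\zeta,\xi)+\sum_{|\beta|=2}F_\beta(\zeta,\xi)\,\partial^\beta\eta,
\]
where $F$ and $F_\beta$ are smooth for $\xi\ne0$ and homogeneous in $\xi$ of degrees $m$ and $m-1$. For $a\in\mathfrak S^m$ and $a'\in\mathfrak S^{m'}$, define
\[
a\sharp a'=a^{(m)}a'+a^{(m-1)}a'^{(m')}+\tfrac1i\partial_\xi a^{(m)}\cdot\partial_xa'^{(m')},\qquad
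a^*=\overline a+\tfrac1i(\partial_\xi\cdot\partial_x)\overline{a^{(m)}}.
\]
The product $\sharp$ is associative, and $(a\sharp a')^*=a'^*\sharp a^*$. By \eqref{unit}, $a^{(m)}\in\Gamma^m_{3/2}$ and $a^{(m-1)}\in\Gamma^{m-1}_{1/2}$. Theorem \ref{calc} therefore shows that
\begin{equation}\label{sharp}
T_aT_{a'}-T_{a\sharp a'}\ \text{ has order }m+m'-\tfrac32,\qquad T_a^*-T_{a^*}\ \text{ has order }m-\tfrac32 .
\end{equation}

Put $\kappa=(1+|\zeta|^2)^{-1}$ and $\mathsf M=I-\kappa\,\zeta\otimes\zeta$. Define $\fa\in\mathfrak S^1$ and $\fm,\fh\in\mathfrak S^2$ by
\[
T_\fa=T_{\kappa\zeta}\cdot\nabla,\qquad T_\fm=-\dive T_{\mathsf M}\nabla,\qquad T_\fh=-\dive T_{\sqrt\kappa\,\mathsf M}\nabla .
\]
One checks that $\dive T_{\kappa\zeta}=-T_{\fa^*}$, $\fm^*=\fm$ and $\fh^*=\fh$. There is a unique $\lambda\in\mathfrak S^1$ with positive principal part such that
\begin{equation}\label{riccati}
\lambda\sharp\kappa\sharp\lambda+\fa^*\sharp\lambda+\lambda\sharp\fa=\fm .
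\end{equation}
Indeed, $\fa$ is purely imaginary, so the terms of degree two give
\[
\lambda^{(1)}=\sqrt{(1+|\zeta|^2)|\xi|^2-(\zeta\cdot\xi)^2}\ \ge|\xi| ,
\]
and the terms of degree one express $2\kappa\lambda^{(1)}\lambda^{(0)}$ linearly in terms of $\nabla^2\eta$. Taking adjoints shows that $\lambda^*$ also solves \eqref{riccati}. Hence $\lambda^*=\lambda$.

\subsection{Paralinearization of the Dirichlet-Neumann operator}

\begin{prop}\label{DN}
We have $G(\eta)\psi=T_\lambda U-T_V\cdot\nabla\eta+O(H^{s+\frac12})$. Moreover, $V$, $B$ and $G(\eta)\psi$ are $O(H^{s-1})$.
\end{prop}

\begin{proof}
{\bf Step 1.} With the notation of \eqref{flat}, set, for $-1<z\le0$,
\[
u=f-T_b\eta,\qquad\tilde w=w-T_{\partial_zw}\eta,\qquad\tilde J=J+\dive(T_w\eta).
\]
Then $\partial_z\tilde J+\dive\tilde w=0$. By \eqref{flat}, $\partial_zw=\nabla b-\zeta\partial_zb$ and $\partial_zb+\dive w=\zeta\cdot\partial_zw$. Bony's decomposition of $\zeta b$ and $\zeta\cdot w$ then gives the exact identities
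\begin{equation}\label{exact}
\begin{aligned}
\tilde w&=\nabla u-T_\zeta\partial_zu+\big(T_{\zeta\partial_zb}-T_\zeta T_{\partial_zb}\big)\eta-R(\zeta,b),\\
\tilde J&=\partial_zu-T_\zeta\cdot\tilde w+\big(T_{\zeta\cdot\partial_zw}-T_\zeta\cdot T_{\partial_zw}\big)\eta-R(\zeta,w).
\end{aligned}
\end{equation}
By \eqref{unit} and interior estimates, $|\nabla^2v|\les\varrho^{\delta-1}$ in $\cS_1$. Interpolating between $C^\delta$ and $W^{1,\infty}$, we obtain
\[
\|\nabla_{x,z}(w,b)(\cdot,z)\|_{C^{1/2}}\les|z|^{\delta-\frac12}\in L^2(-1,0).
\]
By Theorem \ref{calc} (ii) with $\rho=\frac12$ and (iii) with $\rho=\frac32$, the last two terms on each line of \eqref{exact} are $O(L^2_zH^{s+1})$.

{\bf Step 2.} Suppose that, for some $0\le m\le s-\frac12$,
\begin{equation}\label{ind}
\nabla_{x,z}u=O(L^2_zH^m)\quad\text{on }[z_0,0]\text{ for every }z_0\in(-1,0).
\end{equation}
This holds for $m=0$, by the definitions of $u$ and $L$. Below, $z_0$ may increase finitely many times, and constants may depend on it. By \eqref{exact}, $\tilde J=O(L^2_zH^m)$. Solving \eqref{exact} by means of \eqref{sharp}, we find
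\begin{align}
\partial_zu&=T_\kappa\tilde J+T_\fa u+O(L^2_zH^{m+\frac32}),\label{uz}\\
\tilde w&=T_{\mathsf M}\nabla u-T_{\kappa\zeta}\tilde J+O(L^2_zH^{m+\frac32}),\notag
\end{align}
so that $\partial_z\tilde J=T_\fm u-T_{\fa^*}\tilde J+O(L^2_zH^{m+\frac12})$. The function $\Xi=\tilde J-T_\lambda u$ is $O(L^2_zH^m)$ and satisfies
\[
\partial_z\Xi+(T_\lambda T_\kappa+T_{\fa^*})\Xi=\big(T_\fm-T_{\fa^*}T_\lambda-T_\lambda T_\fa-T_\lambda T_\kappa T_\lambda\big)u+O(L^2_zH^{m+\frac12}).
\]
By \eqref{riccati} and \eqref{sharp}, the operator acting on $u$ has order $\frac12$. Since $\Pi u=O(L^2_zH^{m+1})$, the whole right-hand side is $O(L^2_zH^{m+\frac12})$.

The operator $T_\lambda T_\kappa+T_{\fa^*}$ differs from $T_{\kappa(\lambda^{(1)}-i\zeta\cdot\xi)}$ by an operator of order zero. Multiply $\Xi$ by a cut-off in $z$ vanishing near $z_0$, and apply Theorem \ref{calc} (v). The source is $O(L^2_zH^m)$, so $\Xi=O(L^2_zH^{m+1})$ on a smaller interval. In a second application the source is $O(L^2_zH^{m+\frac12})$, and we get
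\begin{equation}\label{Xi}
\Xi=O\big(C^0_zH^{m+1}\cap L^2_zH^{m+\frac32}\big).
\end{equation}
Inserting $\tilde J=T_\lambda u+\Xi$ in \eqref{uz} yields
\[
\partial_z\Pi u-T_{\kappa(\lambda^{(1)}+i\zeta\cdot\xi)}\Pi u=O(L^2_zH^{m+1}),\qquad\Pi u|_{z=0}=\Pi U=O(H^s).
\]
We apply Theorem \ref{calc} (v) backward in $z$, with $\mu=\min\{m+\frac32,s\}$, and recover $\partial_z\Pi u$ from the equation. The low frequencies of $\nabla_{x,z}u$ are controlled by the case $m=0$. Thus \eqref{ind} holds with $m$ replaced by $\min\{m+1,s-\frac12\}$.

{\bf Step 3.} By induction, \eqref{ind} and \eqref{Xi} hold for $m=s-\frac12$. At $z=0$, this means
\[
G(\eta)\psi+\dive(T_V\eta)-T_\lambda U=O(H^{s+\frac12}).
\]
Since $T_{\dive V}\eta=O(H^{s+\frac12})$, the first claim follows, and so does $G(\eta)\psi=O(H^{s-1})$. The bounds on $B=\kappa(\zeta\cdot\nabla\psi+G(\eta)\psi)$ and $V=\nabla\psi-B\zeta$ follow from Theorem \ref{calc} (iv), all the factors being bounded.
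\end{proof}

\subsection{Paralinearization of the full system}
We use two known facts. The first is the maximum principle $\|\phi_F\|_{L^\infty(\Omega)}\le C\|F\|_{L^\infty}$ for the variational extension $\phi_F$ of $F\in H^{1/2}\cap L^\infty$ (see \cite{dP} and \cite[Proposition 2.5]{PN}). This inequality is invariant under dilations. The second is the shape derivative formula (see \cite[Theorem 3.21]{La} and \cite[Section 2]{ABZ1})
\begin{equation}\label{shape}
\partial_t\big(G(\eta)\psi\big)=G(\eta)F-\dive(V\partial_t\eta),\qquad F=\partial_t\psi-B\partial_t\eta .
\end{equation}

\begin{lemm}\label{dtB}
We have $\|\partial_t\eta\|_{C^{1+\delta}}+\|\partial_tB\|_{C_*^{-1/2}}\les1$.
\end{lemm}

\begin{proof}
By \eqref{ww} and \eqref{unit}, $\partial_t\eta$ is bounded in $C^{1+\delta}$, while $\partial_t\psi$ and $F$ are bounded in $C^{\frac12+\delta}$. Differentiate $B=\kappa(\zeta\cdot\nabla\psi+G(\eta)\psi)$ and use \eqref{shape}. Since multiplication by a $C^1$ function preserves $C_*^{-1/2}$, it suffices to bound $G(\eta)F$ in $C_*^{-1/2}$.

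Let $F_a$ be a mollification of $F$ at scale $a\le1$. Then $\|F-F_a\|_{L^\infty}\les a^{1/2}$ and $\|F_a\|_{C^{1+\delta}}\les a^{-1/2}$. We treat $F-F_a$ by the maximum principle and interior estimates, and $F_a$ by the maximum principle and boundary Schauder estimates. This gives $|\nabla\phi_F|\les a^{1/2}\varrho^{-1}+a^{-1/2}$ in $\cS_1$, hence $|\nabla\phi_F|\les\varrho^{-1/2}$. The first identity in \eqref{flux}, applied to $\phi_F$ with $a=2^{-j}$, now gives $\|S_jG(\eta)F\|_{L^\infty}\les2^{j/2}$ for $j\ge0$.
\end{proof}

\begin{prop}\label{system}
The functions $\eta^\flat=\Pi\eta$ and $U^\flat=\Pi U$ satisfy
\[
(\partial_t+T_V\cdot\nabla)\eta^\flat=T_\lambda U^\flat+O(H^{s+\frac12}),\qquad
(\partial_t+T_V\cdot\nabla)U^\flat=-T_\fh\eta^\flat+O(H^s).
\]
\end{prop}

\begin{proof}
The first equation is Proposition \ref{DN}. For the second, Theorem \ref{calc} (iv) gives $H(\eta)=T_\fh\eta+O(H^s)$, and Lemma \ref{dtB} gives $T_{\partial_tB}\eta=O(H^s)$. The functions $V$, $B$ and $\partial_t\eta$ are bounded in $C^1$ and are $O(H^{s-1})$, so the remainders $R(\cdot,\cdot)$ of their products are $O(H^s)$. Modulo $O(H^s)$, we thus have
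\begin{align*}
\partial_tU+g\eta+T_\fh\eta&\equiv-T_V\cdot V-T_BB+T_{\partial_t\eta}B=-T_V\cdot V-T_{V\cdot\zeta}B\\
&\equiv-T_V\cdot(V+T_\zeta B)\equiv-T_V\cdot\nabla U .
\end{align*}
The second line uses Theorem \ref{calc} (ii) with $\rho=1$, and then $\nabla U=V+T_\zeta B+R(\zeta,B)-T_{\nabla B}\eta$. It remains to apply $\Pi$ and to note that $g\Pi\eta=O(H^s)$.
\end{proof}

\section{A priori estimates and blow-up criteria}\label{sec:apriori}

\subsection{A priori estimates}
With powers taken for the product $\sharp$, define
\[
\fp=(\fh\sharp\lambda)^n\sharp\fh\in\mathfrak S^{2s+1},\qquad\fq=\lambda\sharp(\fh\sharp\lambda)^n\in\mathfrak S^{2s}.
\]
These symbols have positive principal parts, and
\begin{equation}\label{pq}
\fp^*=\fp,\qquad\fq^*=\fq,\qquad\fp\sharp\lambda=\fh\sharp\fq .
\end{equation}
We need an energy that is exactly covariant under dyadic dilations, so we build it with the homogeneous quantization $\dot T$ of the Appendix:
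\[
E=\RE\langle\dot T_\fp\eta,\eta\rangle+\RE\big\langle\dot T_\fq(\psi-\dot T_B\eta),\,\psi-\dot T_B\eta\big\rangle .
\]
Since $\sigma\ge s+2$, this is a $C^1$ function of time.

\begin{prop}\label{energy}
At any time when \eqref{unit} holds,
\[
cD^2-CL^2\le E\le C(D^2+L^2),\qquad\Big|\frac{dE}{dt}\Big|\le C(D^2+L^2).
\]
\end{prop}

\begin{proof}
{\bf Step 1.} We first treat $E^\flat=\RE\langle T_\fp\eta^\flat,\eta^\flat\rangle+\RE\langle T_\fq U^\flat,U^\flat\rangle$. The upper bound is clear. Applying Theorem \ref{calc} (ii) to the square roots of the principal symbols and to their inverses, we obtain G\aa rding's inequality
\[
E^\flat\ge c\big(\|\eta^\flat\|^2_{H^{s+\frac12}}+\|U^\flat\|^2_{H^s}\big)-C\big(\|\eta^\flat\|^2_{H^s}+\|U^\flat\|^2_{H^{s-\frac12}}\big).
\]
As $\|T_B\eta\|_{H^s}\les\|\eta^\flat\|_{H^s}$ and $\|\nabla\psi\|_{H^{-1}}\les L$, interpolation gives $E^\flat\ge cD^2-CL^2$.

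We now differentiate $E^\flat$, using Proposition \ref{system}. For $a\in\mathfrak S^m$, Lemma \ref{dtB} gives
\begin{equation}\label{dta}
\partial_ta^{(m)}\in\Gamma^m_0,\qquad\partial_ta^{(m-1)}\in\Gamma^{m-1}_{-1},
\end{equation}
so $T_{\partial_ta}$ has order $m$. Since $V$ is Lipschitz, $T_a(T_V\cdot\nabla)+(T_V\cdot\nabla)^*T_a$ also has order $m$. Hence the time derivatives of $\fp$ and $\fq$, the transport terms and the source terms all contribute at most $C\cN^2$. By \eqref{sharp} and $\fp^*=\fp$, $\fq^*=\fq$, $\fh^*=\fh$, the remaining terms equal
\[
2\RE\langle T_{\fp\sharp\lambda}U^\flat,\eta^\flat\rangle-2\RE\langle T_{\fh\sharp\fq}U^\flat,\eta^\flat\rangle+\RE\langle\mathcal RU^\flat,\eta^\flat\rangle,
\]
where $\mathcal R$ has order $2s+\frac12$. The first two cancel by \eqref{pq}, and the third is at most $C\cN^2$.

{\bf Step 2.} The difference $E-E^\flat$ is a sum over $j\le C$ of terms with the following structure. The $j$-th term is bilinear in a bounded number of dyadic blocks of $\eta$ and $\psi$ at frequencies comparable to $2^j$. It contains one factor $S_i\fp$ or $S_i\fq$, and possibly factors $S_iB$, always with $i\le C$. By \eqref{dta} and Lemma \ref{dtB}, these truncated coefficients and their time derivatives are bounded in $x$, and the symbols have size $O(2^{j(2s-1)})$. Moreover, for $j\le C$,
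\[
\|\Delta_j(\eta,\psi)\|_{L^2}\les2^{-j}L,\qquad\|\Delta_j\partial_t(\eta,\psi)\|_{L^2}\les2^{-j}\cN ,
\]
the second bound by \eqref{ww} and Proposition \ref{DN}. Since $\sum_{j\le C}2^{j(2s-3)}<\infty$, we get $|E-E^\flat|\les L^2$ and $|\frac d{dt}(E-E^\flat)|\les\cN^2$.
\end{proof}

\subsection{Blow-up criteria}

\begin{proof}[Proof of Theorem \ref{main}]
We argue by contradiction, assuming that the left-hand side of \eqref{crit1} or of \eqref{crit2} is finite. Fix $0<h\le\min\{1,h(T^*)\}$ and put $\delta=\eps/2$. We may assume $\delta<\sigma-2-\frac d2$: in part 1 we can decrease $\eps$, and in part 2 this is automatic. Theorem \ref{vel} applies on $[0,T]$ for $T^*/2\le T<T^*$, with constants independent of $T$.

{\bf Step 1.} {\it Bounds on the velocity.} Part 1 of Theorem \ref{vel}, and the second identity in \eqref{flux} with $a=2^{-j}h/4$, give
\begin{equation}\label{low}
|v|\le C\varrho^{\eps-\frac12}\ \text{ in }\cS_{h/2},\qquad\|\nabla\psi\|_{C_*^{\eps-1/2}}\le C\qquad(t<T^*).
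\end{equation}
Part 2, with $p=1$ and $\alpha=\frac52+\eps$, shows that $W=\|v\|_{C^{1+\delta}(\cS_{h/2})}$ is integrable on $(0,T^*)$. By \eqref{low}, $\|B\|_{L^\infty}\le C(a^{-1/2}+aW)$ for $0<a<h/2$, so $\|B\|_{L^\infty}\le C(1+W)^{1/3}$. By interpolation, $\|\eta\|_{C^{2+\delta}}\le C\|\eta\|_{C^{5/2+\eps}}^{2/3}$. From $\nabla\psi=V+B\nabla\eta$ we deduce
\[
\|\nabla\psi\|_{C^{1+\delta}}\le CW+C\|B\|_{L^\infty}\|\eta\|_{C^{2+\delta}}\le C\big(1+W+\|\eta\|_{C^{\frac52+\eps}}\big).
\]
Therefore
\begin{equation}\label{B}
\cB:=1+\|\eta\|_{C^{\frac52+\delta}}+\|\nabla\psi\|_{C^{1+\delta}}\in L^1(0,T^*).
\end{equation}

{\bf Step 2.} {\it Proof of \eqref{crit1}.} Here $\eta$ is bounded in $C^{2+\eps}$. Theorem \ref{vel}, with $p=\infty$, $\alpha=2+\eps$ and $r=\frac12$, shows that $\nabla\psi$ is bounded in $C^{1/2}\subset B^0_{\infty,1}$. Together with \eqref{B}, this contradicts \eqref{PN}.

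{\bf Step 3.} {\it Rescaling.} We turn to \eqref{crit2}. Let $n$ be the least integer with $\frac{3n}2\ge\frac{d+1}\eps$, and let $s=\frac{3n+1}2$. Then $n\ge3$ and $\sigma\ge s+2$. Fix $t<T^*$, and let $\Lambda$ be the least power of $2$ such that $\Lambda\ge8/h$ and $\Lambda^{\frac32+\delta}\ge\cB(t)$. Let $(\tilde\eta,\tilde\psi)$ be the image of the solution under \eqref{scaling}. It solves \eqref{ww} with gravity $\tilde g=\Lambda^{-2}g$ and a dilated bottom.

We check \eqref{unit} at the rescaled time, with $A_1$ independent of $t$. The distance to the bottom is at least $8$, and $\tilde g$, $\tilde g\tilde\eta$, $\nabla\tilde\eta$ are bounded. By the choice of $\Lambda$, the H\"older seminorms $[\nabla^2\tilde\eta]_{\frac12+\delta}$ and $[\nabla^2\tilde\psi]_\delta$ are at most $1$. By \eqref{low}, $|\tilde v|\le C\tilde\varrho^{\,\eps-\frac12}$ in $\cS_4$, so $\tilde\phi$ has bounded oscillation on subsets of $\cS_4$ of bounded diameter. It follows that $\|\nabla\tilde\eta\|_{C^{3/2+\delta}}+\|\nabla\tilde\psi\|_{C^{1+\delta}}\le C$. The local Schauder estimates, applied to $\tilde\phi$ minus a constant, give $\|\tilde v\|_{C^{1+\delta}(\cS_2)}\le C$. This proves \eqref{unit}.

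Since $\Lambda$ is a power of $2$,
\[
\tilde E=\Lambda^{d+1-2s}E,\qquad\tilde D^2=\Lambda^{d+1-2s}D^2,\qquad\tilde L^2=\Lambda^dL^2 .
\]
Also $L\le C$, by conservation of energy and the bound on the slope. Proposition \ref{energy} thus gives, with constants independent of $t$,
\begin{equation}\label{scaled}
cD^2-C\Lambda^{2s-1}\le E\le C\big(D^2+\Lambda^{2s-1}\big),\qquad
\Big|\frac{dE}{dt}\Big|\le C\Lambda^{\frac32}\big(D^2+\Lambda^{2s-1}\big).
\end{equation}

{\bf Step 4.} {\it Conclusion.} The pair $(\eta,\nabla\psi)$ is bounded in $C^{1+\eps}\times C_*^{\eps-1/2}$. By Bernstein's inequality, its norm in $C_*^{s+\frac12-\frac d2}\times C_*^{s-1-\frac d2}$ is at most $C(1+D)$. Interpolation yields
\begin{equation}\label{interp}
\Lambda^{\frac32+\delta}\le C\cB\le C(1+D)^\vartheta,\qquad\vartheta=\frac{\frac32+\delta-\eps}{s-\frac12-\frac d2-\eps}.
\end{equation}
The inequality $\vartheta(s-\frac12)<\frac32+\delta$ is equivalent to $\eps(s-\frac12)>(\frac32+\delta)(\frac d2+\eps)$, which holds because $\eps(s-\frac12)\ge d+1$. Hence $\Lambda^{2s-1}\le C(1+D)^{2\vartheta'}$ for some $\vartheta'<1$. By \eqref{scaled}, for a suitable constant $C_1$,
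\[
E+C_1\ge c(1+D^2),\qquad\frac d{dt}(E+C_1)\le C\cB\,(E+C_1).
\]
By \eqref{B} and Gr\"onwall's lemma, $D$ is bounded on $[0,T^*)$. By \eqref{interp}, so is $\cB$. This contradicts \eqref{PN}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curv}]
Suppose that all three alternatives fail, the third for some $q$ and $\eps$. Then $\eta$ is bounded, since it is uniformly Lipschitz and bounded in $L^2$. The matrix $\mathsf K=\sqrt\kappa\,\mathsf M$ is uniformly elliptic, and
\[
\dive(\mathsf K\nabla\partial_i\eta)=-\partial_iH(\eta),\qquad\mathsf K:\nabla^2\eta=-H(\eta).
\]
The De Giorgi-Nash estimate \cite[Theorem 8.24]{GT}, applied to the first equation, bounds $\eta$ in $C^{1+\eps_1}$ uniformly in time, for some $0<\eps_1\le\eps$. (For $d=1$ this is immediate from the second equation.) In particular, $\mathsf K$ has a uniform modulus of continuity. Freezing coefficients in the second equation on balls of a small fixed radius, we get for $\mu=\frac12+\eps_1$
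\[
\|\eta\|_{C^{2+\mu}}\le C\big(\|H(\eta)\|_{C^\mu}+\|\mathsf K\|_{C^\mu}\|\eta\|_{W^{2,\infty}}\big).
\]
By interpolation with $C^{1+\eps_1}$, the last product is at most $C(1+\|\eta\|_{C^{2+\mu}})^{1-2\eps_1/3}$, so it can be absorbed. Thus $\eta\in L^1_tC^{\frac52+\eps_1}$, which contradicts \eqref{crit2}.
\end{proof}

\section{Appendix: Paradifferential calculus}

Let $\varphi\in C_0^\infty(\R^d)$ be even, equal to $1$ for $|\xi|\le1.1$ and to $0$ for $|\xi|\ge1.9$. For $j\in\mathbf Z$, put $S_j=\varphi(2^{-j}D)$ and $\Delta_j=S_j-S_{j-1}$. For a symbol $a(x,\xi)$, with $S_j$ acting in $x$, set
\[
T_a=\sum_{j\ge0}(S_{j-3}a)(x,D)\Delta_j,\qquad\dot T_a=\sum_{j\in\mathbf Z}(S_{j-3}a)(x,D)\Delta_j,\qquad R(a,u)=au-T_au-T_ua .
\]
The $j$-th summand has its output at frequencies $0.3\cdot2^j\le|\xi|\le2.2\cdot2^j$. With $\Pi=I-S_{-3}$, we therefore have $T_a=\Pi T_a=T_a\Pi$. The operator $T_a$ differs from that of \cite{PN} only at bounded frequencies, which does not affect the statements below.

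The class $\Gamma^m_\rho$ consists of the symbols such that $\partial_\xi^\beta a(\cdot,\xi)$ has norm $O(|\xi|^{m-|\beta|})$ for $|\xi|\ge\frac12$. The norm is that of $W^{\rho,\infty}$ if $\rho\ge0$, and of $C^\rho_*$ if $\rho<0$. An operator has order $m$ if it maps $H^\mu$ to $H^{\mu-m}$ for every $\mu$. The following results can be found in \cite{Me} and \cite[Section 2]{ABZ2}; they are collected in \cite[Section 6]{PN}.

\begin{theo}\label{calc}
In (i) and (ii), the operator norms are bounded by a seminorm of $a$, or by a product of seminorms of $a$ and $a'$.
\begin{enumerate}
\item[(i)] If $a\in\Gamma^m_\rho$ with $\rho\le0$, then $T_a$ has order $m-\rho$.
\item[(ii)] Let $a\in\Gamma^m_\rho$ and $a'\in\Gamma^{m'}_\rho$ with $\rho>0$, and set
\[
a_1=\sum_{|\beta|<\rho}\frac{\partial_\xi^\beta a\,\partial_x^\beta a'}{i^{|\beta|}\beta!},\qquad a_2=\sum_{|\beta|<\rho}\frac{\partial_\xi^\beta\partial_x^\beta\overline a}{i^{|\beta|}\beta!}.
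\]
Then $T_aT_{a'}-T_{a_1}$ has order $m+m'-\rho$, and $T_a^*-T_{a_2}$ has order $m-\rho$.
\item[(iii)] If $\mu+\rho>0$, then $\|R(a,u)\|_{H^{\mu+\rho}}\le C\|a\|_{C^\rho_*}\|u\|_{H^\mu}$.
\item[(iv)] If $F$ is smooth, $F(0)=0$ and $\mu>0$, then, for vector-valued $u$,
\[
\|F(u)\|_{H^\mu}\le C(\|u\|_{L^\infty})\|u\|_{H^\mu},\qquad\|F(u)-T_{F'(u)}u\|_{H^{\mu+\frac32}}\le C(\|u\|_{C^{3/2}})\|u\|_{H^\mu}.
\]
\item[(v)] Let $a\in\Gamma^1_{1/2}$ satisfy $\RE a\ge c|\xi|$, and let $\partial_zu+T_au=F$ on $[z_0,z_1]$. Then, for every $\mu\in\R$,
\[
\|u\|_{C^0_zH^\mu\cap L^2_zH^{\mu+\frac12}}\le C\big(\|u(z_0)\|_{H^\mu}+\|F\|_{L^2_zH^{\mu-\frac12}}\big),
\]
where $C$ depends only on $d$, $\mu$, $c$, $z_1-z_0$ and seminorms of $a$.
\end{enumerate}
\end{theo}

\end{document}
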